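\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb,hyperref}
\numberwithin{equation}{section}

\newcommand{\Ff}{\mathcal F}
\newcommand{\Gg}{\mathcal G}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Cc}{\mathbb C}
\newcommand{\Qq}{\mathbb Q}
\newcommand{\Rr}{\mathbb R}
\newcommand{\Mm}{\mathbf M}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\bir}{\dashrightarrow}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{nota}[thm]{Notation}

\begin{document}

\title{Minimal models for corank one foliations of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, in every dimension, that a corank one foliation of general type with simple singularities has a minimal model. On fourfolds, every minimal model program for a corank one foliation with simple singularities terminates.
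\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties in this paper are defined over $\Cc$.

The minimal model program (MMP) predicts that a foliation with mild singularities can be transformed, by divisorial contractions and flips, into a Mori fiber space or a foliation with nef canonical class. This is known on surfaces \cite{McQ08,Bru15} and for corank one foliations on threefolds \cite{Spi20,CS21,SS22}.

In higher dimensions, much of the progress concerns algebraically integrable foliations. For these one has the cone theorem \cite{ACSS21}, the ACC for lc thresholds \cite{DLM23}, and contractions and flips \cite{CHLX23,LMX25}. Das, Liu and Mascharak \cite{DLM23} point to the MMP for foliations in dimension at least four as the problem behind this line of work. The proofs in the integrable case use the fibration defining the foliation to pass to an ordinary pair. In general there is no such fibration, and the invariant hypersurfaces through a singular point may be transcendental or even divergent.

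Our main result is the analogue for corank one foliations of the existence of minimal models for varieties of general type \cite{BCHM10}. It assumes no integrability.

\begin{thm}[Minimal models for foliations of general type]\label{thm:main}
Let $X$ be a smooth projective variety and $\Ff$ a corank one foliation on $X$ with simple singularities. Assume that $K_\Ff$ is big. Then there is a finite sequence of $K_\Ff$-divisorial contractions and $K_\Ff$-flips $X\bir Y$ such that $Y$ is projective, $\Qq$-factorial and klt, the induced foliation $\Ff_Y$ is canonical, and $K_{\Ff_Y}$ is nef.
\end{thm}

Simple singularities (Definition \ref{def:simple}) are the final forms in the reduction of singularities of corank one foliations, and they include saddle-nodes. Reduction to them is a theorem in dimension at most three \cite{Can04} and is expected in general. We do not address that problem here.

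The closest earlier result is due to Cascini and Spicer \cite{CS26}, who construct minimal models in every dimension when $K_\Ff$ is big and $\Ff$ is \emph{smooth}. In that case $\Ff$ has local first integrals, and every step of the program is a step of a $K_X$-MMP. Both properties fail for simple singularities, already on surfaces.

Theorem \ref{thm:main} is a special case of the next statement. Log smooth triples are defined in Definition \ref{def:simple}, and general ample $\Rr$-divisors in Section \ref{sec:scaling}.

\begin{thm}[MMP with scaling]\label{thm:scaling}
Let $(X,\Ff,B)$ be a log smooth triple of corank one with $\lfloor B\rfloor=0$. Then the $(K_\Ff+B)$-MMP with scaling of a general ample $\Rr$-divisor exists. It terminates if either
\begin{enumerate}
\item $K_\Ff+B$ is not pseudo-effective, or
\item $a(K_\Ff+B)+b(K_X+B)$ is big for some $a,b\in\Rr$.
\end{enumerate}
The outcome is a minimal model if $K_\Ff+B$ is pseudo-effective, and a Mori fiber space otherwise.
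\end{thm}

When $B=0$, condition (2) holds if $K_\Ff+\epsilon K_X$ is big for some $\epsilon$. It also holds for every $\Ff$ if $K_X$ or $-K_X$ is big. For smooth foliations with $B=0$, the Mori fiber space in case (1) is constructed in \cite{CS26}.

In dimension four, neither positivity nor scaling is needed.

\begin{thm}[MMP on fourfolds]\label{thm:four}
Let $(X,\Ff,B)$ be as in Theorem \ref{thm:scaling}, with $\dim X\le4$. Then every $(K_\Ff+B)$-MMP can be run and terminates.
\end{thm}

Both theorems come from a reduction of foliated flips to ordinary flips.

\begin{thm}[Reduction to ordinary flips]\label{thm:reduction}
Let $(X,\Ff,B)$ be as in Theorem \ref{thm:scaling}, and let $X=X_0\bir X_1\bir\cdots$ be an infinite $(K_\Ff+B)$-MMP. Assume that it is an MMP with scaling of a general ample $\Rr$-divisor, or that $\dim X\le 4$. Then for $i\gg0$ the divisors $K_{\Ff_i}$ and $K_{X_i}$ have the same degree on the contracted ray, and $X_i\bir X_{i+1}$ is a flip of the klt pair $(X_i,B_i)$.
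\end{thm}

In particular, termination of klt flips in dimension $n$ would give termination in Theorem \ref{thm:scaling} in dimension $n$ without conditions (1) and (2).

The canonical ring of a foliation of general type need not be finitely generated, even on a surface \cite{McQ08}. Two of the usual consequences of finite generation nevertheless hold.

\begin{cor}\label{cor:volume}
Let $(X,\Ff,B)$ be as in Theorem \ref{thm:scaling}, with $K_\Ff+B$ big. Then $K_\Ff+B$ has a Zariski decomposition with nef rational positive part on a birational model, and its volume is rational.
\end{cor}

The termination statements use recent preprints on the ordinary MMP \cite{Has26,HH26,OAI26a,OAI26b}. Theorem \ref{thm:input} lists exactly what we take from them. We leave the following open.

\begin{ques}
In dimension at least five, does $(X,\Ff,B)$ have a minimal model when $K_\Ff+B$ is pseudo-effective but condition (2) of Theorem \ref{thm:scaling} fails? Is there an analogue of Theorem \ref{thm:main} in higher corank?
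\end{ques}

Several ideas in the proof are borrowed. The use of separatrices as the boundary of an ordinary pair is due to Spicer and Cascini--Spicer \cite{Spi20,CS21}. Spicer and Svaldi \cite{SS22} combined special termination with the Bott connection on threefolds, and Bott vanishing on singular models is also central to \cite{CS26}. Our special termination uses Shokurov's counting of divisors with small log discrepancy (see \cite{Fuj07}). Adjunction to finite covers of lc centers is used for a similar purpose in \cite{HH26}.

The main new tool is Proposition \ref{prop:trunc}. It shows that the formal separatrices, truncated by a suitable ideal, define an algebraic divisor on a resolution, and that what remains of the normal bundle is relatively nef. This produces algebraic generalized pairs without convergence, first integrals or approximation of separatrices. These pairs give both the steps of the MMP and the adjunction formula needed for termination.

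\medskip
\noindent\textit{Structure of the paper}. Section \ref{sec:prelim} contains the local theory of simple singularities and the results that we quote. In Section \ref{sec:adm} we introduce admissible models and prove a vanishing theorem and an adjunction formula for them. In Section \ref{sec:mmp} we run the MMP in this class and prove special termination. Section \ref{sec:proofs} deduces the results stated above.

\section{Preliminaries}\label{sec:prelim}

We follow \cite{KM98} for pairs, \cite{BZ16,TX24} for generalized pairs, and \cite{DLM23} for foliations. Thus $\epsilon(E)=0$ if the prime divisor $E$ is invariant, and $\epsilon(E)=1$ otherwise. For a corank one foliation $\Gg$ on a normal variety $V$ we put $N_\Gg:=K_\Gg-K_V$. The sheaf $\Oo_V(-N_\Gg)\subset\Omega_V^{[1]}$ is the conormal sheaf of $\Gg$.

\subsection{Simple singularities}

A tuple $(\lambda_i)$ of complex numbers is \emph{non-resonant} if $\sum w_i\lambda_i\neq0$ for all non-negative integers $w_i$ that are not all zero.

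\begin{defn}[{cf. \cite{Can04,CS21}}]\label{def:simple}
A corank one foliation $\Ff$ on a smooth $n$-fold $X$ has \emph{simple singularities} if the following holds at every closed point $x$. There are formal coordinates $x_1,\dots,x_n$ and an integer $r\ge1$ such that the conormal sheaf is generated by $\omega=s_x\eta$, where $s_x=x_1\cdots x_r$ and $\eta$ has one of the forms
\begin{enumerate}
\item[(a)] $\eta=\sum_{i=1}^r\lambda_i\,dx_i/x_i$, with $(\lambda_1,\dots,\lambda_r)$ non-resonant;
\item[(b)] $\eta=du/u+\psi(u)\sum_{i=2}^r\lambda_i\,dx_i/x_i$, where $u=x_1^{p_1}\cdots x_k^{p_k}$ with $1\le k\le r$ and positive integers $p_i$, where $0\ne\psi\in u\Cc[[u]]$, and where $(\lambda_{k+1},\dots,\lambda_r)$ is non-resonant.
\end{enumerate}
In both cases we write $\eta=\sum_{i\le r}a_i\,dx_i/x_i$. The points with $r=1$ are the regular points of $\Ff$.

We call $(X,\Ff,B)$ a \emph{log smooth triple} if moreover $X$ is projective and $B$ is a $\Qq$-boundary whose support lies in $\{x_{r+1}\cdots x_n=0\}$, for a suitable choice of such coordinates at each point.
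\end{defn}

For the rest of the paper we fix a log smooth triple $(X,\Ff,B)$ of dimension $n\ge2$ with $\lfloor B\rfloor=0$.

\begin{nota}
A \emph{model} is a $\Qq$-factorial projective variety $Y$ with a birational contraction $X\bir Y$. We write $\Ff_Y$ and $B_Y$ for the transforms of $\Ff$ and $B$, and put
\[
N_Y:=N_{\Ff_Y},\qquad L_Y:=K_{\Ff_Y}+B_Y=K_Y+B_Y+N_Y.
\]
A \emph{resolution} is a smooth projective variety $W$ with compatible birational morphisms $p\colon W\to X$ and $q\colon W\to Y$. We require the exceptional loci and the other algebraic divisors under discussion to have simple normal crossings, and we freely pass to higher resolutions.

For a prime divisor $E$ over $X$, put
\[
A_Y(E):=1+a(E,Y,B_Y),\qquad A_{\Ff_Y}(E):=\epsilon(E)+a(E,\Ff_Y,B_Y),
\]
and $\nu_Y(E):=A_Y(E)-A_{\Ff_Y}(E)$. If $E$ is a divisor on $W$, then
\begin{equation}\label{eq:nu}
\nu_Y(E)=\ord_E(q^*N_Y-N_{\Ff_W})+1-\epsilon(E)=\nu_X(E)+\ord_E(q^*N_Y-p^*N_X).
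\end{equation}
\end{nota}

The number $\nu_Y(E)$ is a logarithmic order of vanishing. Let $z$ be an equation of $E$, and let $\omega$ be an $m$-th root of a local generator of $\Oo_Y(-mN_Y)$. At the generic point of $E$, the form $z^{-\nu_Y(E)}q^*\omega$ is a non-vanishing logarithmic form. Its residue is non-zero exactly when $E$ is invariant. Hence, under a quasi-\'etale cover, $\nu_Y(E)$ is multiplied by the ramification index, as $A_Y(E)$ is.

A subvariety of $X$ is \emph{tangent} if the local generators of the conormal sheaf pull back to zero on a desingularization of it. Points are tangent, and so are subvarieties of tangent subvarieties. A closed subset is tangent if its components are.

\begin{lem}\label{lem:residue}
Let $\phi\colon\widehat\Oo_{X,x}\to R=\Cc[[y_1,\dots,y_d]]$ be a local $\Cc$-algebra homomorphism. Then $\phi^*\omega=0$ if and only if $\phi(s_x)=0$. If $\phi(s_x)\ne0$ and $\tau$ is a prime factor of $\phi(s_x)$, then $\phi^*\eta$ has a logarithmic pole along $\{\tau=0\}$, and its residue
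\[
\sum_{i\le r}w_i\,\phi(a_i)\in R/(\tau),\qquad w_i:=\ord_\tau\phi(x_i),
\]
is non-zero.
\end{lem}

\begin{proof}
If $\phi(x_i)=0$ for some $i\le r$, then clearly $\phi^*\omega=0$. So it suffices to prove the last assertion. The $w_i$ are not all zero, which settles case (a). In case (b), if $w_i>0$ for some $i\le k$, then $\tau$ divides $\phi(u)$ and the residue is $\sum_{i\le k}w_ip_i>0$. Otherwise $\phi(u)\ne0$ in the domain $R/(\tau)$, and the residue is $\psi(\phi(u))\sum_{i>k}w_i\lambda_i\neq0$.
\end{proof}

\begin{lem}\label{lem:inv}
Let $f\colon S\to X$ be a morphism from a smooth projective variety whose image is not tangent. A smooth prime divisor $E\subset S$ is $f^{-1}\Ff$-invariant if and only if $f(E)$ is tangent. If $f$ is birational, then for every closed point $w\in E$,
\[
\nu_X(E)=\ord_Ef^*s_{f(w)},
\]
where the order is computed in $\widehat\Oo_{S,w}$.
\end{lem}

\begin{proof}
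Let $\nu$ be this order and let $z$ be an equation of $E$. By Lemma \ref{lem:residue} applied to $E$, we have $\nu>0$ if and only if $f(E)$ is tangent. If $\nu>0$, the same lemma shows that $z^{-\nu}f^*\omega$ is logarithmic along $E$ with non-zero residue. If $\nu=0$, then $f^*\omega$ restricts to a non-zero form on $E$. Both assertions follow.
\end{proof}

\begin{lem}\label{lem:sweep}
Let $f\colon S\to X$ and $g\colon S\to T$ be morphisms of projective varieties, and let $P\subset S$ be a closed subset with $g(P)=T$. If $f$ maps $P$ and the general fibers of $g$ to tangent sets, then $f(S)$ is tangent.
\end{lem}

\begin{proof}
Suppose not. After blowing up and taking the Stein factorization, we may assume that $S$ is smooth, $P$ is a smooth prime divisor, and $g$ has connected fibers. The general fibers are tangent to $f^{-1}\Ff$, so this foliation is defined by $g^*\beta$ for a non-zero rational $1$-form $\beta$ on $T$. As $P$ dominates $T$, it is not invariant. This contradicts Lemma \ref{lem:inv}.
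\end{proof}

\begin{defn}
A \emph{special center} of a model $Y$ is a subvariety of codimension at least two that is the center of a divisor $E$ with $A_{\Ff_Y}(E)=0$.
\end{defn}

\begin{lem}\label{lem:centers}
We have $A_\Ff(E)\ge0$ for all $E$, and $X$ has finitely many special centers. Let $Z$ be one of codimension $c$, and let $x\in Z$ be general. Then $x\notin\Supp B$, and at $x$ we have $r=c$ and $Z=\{x_1=\dots=x_c=0\}$.
\end{lem}

\begin{proof}
Let $x$ be a closed point of the center of $E$. By Lemma \ref{lem:inv}, $A_\Ff(E)$ is the log discrepancy of a branch of $E$ for the normal crossings boundary $\operatorname{div}(s_x)+B$ on $\operatorname{Spec}\widehat\Oo_{X,x}$. So it is non-negative, and if it vanishes then the center of the branch is a stratum of $\{s_x=0\}$.

Suppose that a subvariety $V\subsetneq X$ has a formal branch at $x$ lying in exactly $j$ of the hypersurfaces $\{x_i=0\}$, $i\le r$. The divisor obtained by blowing up $V$ has $\nu_X=j$, so $\ord_V\omega\le\max\{j-1,0\}$. On the other hand $\ord_x\omega=r-1$. Taking $V=Z$ and $x\in Z$ general gives $r=c$. Then $Z\not\subset\Supp B$ by Definition \ref{def:simple}. Taking $V\supsetneq Z$ shows that $Z$ is an irreducible component of the closed set $\{y\mid\ord_y\omega\ge c-1\}$. This proves finiteness.
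\end{proof}

\subsection{The minimal model program for pairs}

\begin{thm}\label{thm:input}
The following hold.
\begin{enumerate}
\item A projective NQC lc generalized pair with pseudo-effective log canonical class has an MMP that terminates with a minimal model.
\item If $(Y,\Delta)$ is a projective $\Qq$-factorial klt pair and $\Delta\geq A\geq0$ for an ample $\Rr$-divisor $A$, then every $(K_Y+\Delta)$-MMP terminates.
\item Every MMP for a projective klt pair of dimension at most four with rational boundary terminates.
\end{enumerate}
\end{thm}

For rational data, the minimal model in (1) is constructed in \cite{OAI26a}. As stated, (1) follows from \cite[Theorems A and B]{TX24} and the existence of relative minimal models for smooth varieties, which is contained in \cite{HH26}. We use (1) only in dimension at most $n-2$; in dimension at most four it is already in \cite{TX24}. For (2) see \cite{Has26,HH26}. Part (3) is classical in dimension at most three and is \cite{OAI26b} in dimension four.

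Let $\sigma_P$ denote Nakayama's asymptotic order of vanishing along a divisor $P$ \cite{Nak04}. We recall that if $h$ is a birational morphism, $H$ is nef and $\Gamma\ge0$ is $h$-exceptional, then $\sigma_P(h^*H+\Gamma)=\ord_P\Gamma$.

\begin{lem}\label{lem:affine}
Let $(T,\Delta+t\Theta,\Mm+t\mathbf G)$, $t\in[0,\delta]$, be projective NQC lc generalized pairs, where $\delta>0$, $\Theta\ge0$ and $\mathbf G$ is NQC. Assume that their log canonical classes $L+tG$ are pseudo-effective. Then there is $t_0>0$ such that $t\mapsto\sigma_P(L+tG)$ is affine on $[0,t_0]$ for every prime divisor $P$ over $T$.
\end{lem}

\begin{proof}
Pass to a log resolution and give the exceptional divisors coefficient one. This changes each function by an affine one, so we may assume that $T$ is smooth. Take a terminating $L$-MMP $T\bir T'$. It consists of steps of an $(L+tG)$-MMP for all $t$ in some interval $[0,\delta']$, so the corresponding generalized pairs on $T'$ are lc.

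For $0<t_0\ll\delta'$, take a terminating $(L+t_0G)$-MMP $T'\bir T''$. By the bound on the lengths of extremal rays, its steps are $L$-trivial (see \cite[Section 3]{HL22}). So for all $t\in[0,t_0]$ the map $T\bir T''$ is $(L+tG)$-non-positive and $L+tG$ is nef on $T''$. The lemma follows.
\end{proof}

\section{Admissible models and adjunction}\label{sec:adm}

The MMP does not preserve simple singularities. In this section we study a weaker condition that it does preserve.

\subsection{Admissible models and their basic properties}

\begin{defn}
A model $Y$ is \emph{admissible} if:
\begin{enumerate}
\item[(A1)] $(Y,B_Y)$ is klt.
\item[(A2)] $A_{\Ff_Y}(E)\ge A_\Ff(E)$ for all $E$, with equality only if $X\bir Y$ is an isomorphism at the generic point of the center of $E$.
\item[(A3)] $\nu_Y(E)=0$ for every non-invariant $E$.
\item[(A4)] Every divisor whose center on $Y$ is a point is invariant.
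\end{enumerate}
A closed subset $V\subset Y$ is \emph{tangent} if $p(q^{-1}(V))$ is tangent.
\end{defn}

By Lemma \ref{lem:inv}, $X$ itself is admissible.

\begin{lem}\label{lem:basic}
Let $Y$ be admissible.
\begin{enumerate}
\item If $V_0\subset W$ is a subvariety and $p(V_0)$ is tangent, then $q(V_0)$ is tangent. In particular, a divisor over $Y$ is invariant if and only if its center on $Y$ is tangent.
\item The special centers of $Y$ are tangent, and they are birational transforms of special centers of $X$.
\item $0\le\nu_Y(E)\le A_Y(E)$ for all $E$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Call a subset of $W$ tangent if its image in $X$ is. By (A4) and Lemma \ref{lem:inv}, the fibers of $q$ are tangent. Suppose that $q^{-1}(q(V_0))$ has a non-tangent component, and let $T\subset Y$ be its image. Let $P'$ be the union of the non-tangent components of $q^{-1}(T)$. Let $P$ be the union of its other components and of $V_0\cap q^{-1}(T)$. Both sets map onto $T$, and the fibers of $q$ are connected. So $P\cap S$ maps onto $T$ for some component $S$ of $P'$. This contradicts Lemma \ref{lem:sweep}.

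(2) If $A_{\Ff_Y}(E)=0$, then $E$ is invariant by (A1) and (A3). The second assertion follows from (A2) and Lemma \ref{lem:centers}.

(3) The upper bound says that $A_{\Ff_Y}(E)\geq0$. For the lower bound, pass to a local index one cover of $N_Y$. It is klt, so a generator of its conormal sheaf pulls back to a regular form on any resolution \cite{GKKP11}.
\end{proof}

\subsection{Bott vanishing}

\begin{prop}\label{prop:bott}
Let $Y$ be admissible, and let $C\subset Y$ be a tangent curve that meets no special center. Then $N_Y\cdot C=0$.
\end{prop}

\begin{proof}
Let $U\subset Y$ be the complement of the special centers. Outside a closed subset of codimension at least three, $U$ is \'etale locally the quotient of a smooth variety $\widetilde U$ by a finite group acting freely in codimension one \cite[Section 9]{GKKP11}.

We claim that the foliation on $\widetilde U$ is regular in codimension two. Otherwise, blow up a codimension two component of its singular locus to obtain a divisor $\widetilde E$. The defining form vanishes along $\widetilde E$, so $\nu(\widetilde E)\ge2-\epsilon(\widetilde E)$. By (A3), $\widetilde E$ is invariant, and hence $\nu(\widetilde E)\ge2\ge A(\widetilde E)$. This gives a special center meeting $U$, which is absurd. So there is a closed subset $\Sigma\subset U$ of codimension at least three such that $U^\circ:=U\setminus\Sigma$ is covered by such charts, with regular foliations.

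Choose $m$ with $mN_Y$ Cartier, and local generators $\sigma_\alpha=g_{\alpha\beta}\sigma_\beta$ of $\Oo_U(-mN_Y)$. Let $\gamma\in H^1(U,\Omega_U^{[1]})$ be the class of the cocycle $\frac1m\,dg_{\alpha\beta}/g_{\alpha\beta}$, and put $\mathcal Q:=\Omega_U^{[1]}/\Oo_U(-N_Y)$. On a chart of $U^\circ$, a root $\omega_\alpha=\sigma_\alpha^{1/m}$ is a nowhere vanishing integrable form. So $d\omega_\alpha=\theta_\alpha\wedge\omega_\alpha$ for a form $\theta_\alpha$ that is unique modulo $\omega_\alpha$. Averaging over the finite group shows that $\theta_\alpha$ defines a section of $\mathcal Q$. In $\mathcal Q$ we have $\theta_\alpha-\theta_\beta=\frac1m\,dg_{\alpha\beta}/g_{\alpha\beta}$. Therefore $\gamma|_{U^\circ}$ comes from $H^1(U^\circ,\Oo(-N_Y))$.

The sheaf $\Oo_Y(-N_Y)$ is Cohen--Macaulay \cite[Corollary 5.25]{KM98}, so restriction from $U$ to $U^\circ$ is surjective on its $H^1$. The sheaf $\Omega_U^{[1]}$ is reflexive, so restriction is injective on its $H^1$. Hence $\gamma$ is represented on all of $U$ by a cocycle of sections of the conormal sheaf.

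By \cite{GKKP11}, these sections pull back to regular forms on a resolution $W$. Choose $W$ with a divisor $E$ that maps onto $C$. Since $E$ is invariant, the forms restrict to zero on $E$. Thus $c_1(q^*N_Y|_E)=0$ in $H^1(E,\Omega_E^1)$, and $N_Y\cdot C=0$.
\end{proof}

\subsection{Truncation of separatrices}

\begin{prop}\label{prop:trunc}
Let $Y$ be admissible, and let $J\subset\Oo_Y$ be an ideal whose zero set is tangent. Then there are a resolution $W$, with $J\Oo_W=\Oo_W(-D)$, and a $\Qq$-divisor $0\le\Phi\le D$ such that
\begin{equation}\label{eq:trunc}
\ord_E\Phi=\min\{\nu_Y(E),\ord_EJ\}
\end{equation}
for every prime divisor $E$ over $X$. The divisor $M:=q^*N_Y-\Phi$ has the following properties.
\begin{enumerate}
\item Near $\Supp(D-\Phi)$ we have $M=p^*N_X-\Xi$. Here $\Xi$ is an integral divisor with formal equation $p^*s_{p(w)}$ at each closed point $w\in\Supp(D-\Phi)$.
\item $M\cdot C\ge0$ for every curve $C\subset\Supp(D-\Phi)$.
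\end{enumerate}
\end{prop}

\begin{proof}
Consider any resolution $W$ with $J\Oo_W=\Oo_W(-D)$. Put $\Lambda:=q^*N_Y-p^*N_X$, and fix an integer $a>0$ with $aN_Y$ Cartier. Let $\Phi_W$ be the divisor whose coefficients are given by \eqref{eq:trunc} for the prime divisors on $W$.

For a closed point $w\in W$, let $z_w$ be an equation of $aD$. Let $t_w$ be the product of $(p^*s_{p(w)})^a$ and an equation of $a\Lambda$. These are compatible with pullback to higher resolutions. By \eqref{eq:nu} and Lemma \ref{lem:inv}, $t_w$ has order $a\nu_Y(E)$ along every smooth divisor $E$ through $w$. So $t_w\in\widehat\Oo_{W,w}$ by Lemma \ref{lem:basic}(3). Dividing $t_w$ and $z_w$ by an equation of $a\Phi_W$ gives coprime elements $t_w',z_w'$. To prove \eqref{eq:trunc}, it suffices to find $W$ such that $(t'_w,z'_w)$ is the unit ideal for every $w$.

\smallskip
\emph{Step 1. Every minimal prime $\mathfrak p$ of $(t'_w,z'_w)$ defines a formal branch of an algebraic subvariety of codimension two. Only finitely many subvarieties of $W$ arise in this way.}

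The prime $\mathfrak p$ has height two. It contains an equation $\zeta$ of a component of $D$, and a prime factor $\tau$ of $t_w'$ that is coprime to $\zeta$. If $\tau$ defines a component of $\Lambda$, then $\mathfrak p$ defines a branch of the intersection of two divisors from a finite list.

Otherwise $\tau$ divides $p^*s$, where $s=s_{p(w)}$. So does $\zeta$, because the components of $D$ are invariant. Let $h$ be the product of the distinct prime factors of $p^*s$. The form $h\,p^*\eta$ is regular and vanishes on $\{\zeta=\tau=0\}$. By Lemma \ref{lem:residue}, it is not divisible by a factor of $h$. It is not divisible by any other prime either, since by Lemma \ref{lem:inv} every divisor along which $p^*\omega$ vanishes lies in $\{p^*s=0\}$. Hence $h\,p^*\eta$ generates the conormal sheaf of $\Ff_W$. So $\mathfrak p$ defines a branch of a codimension two component of $\Sing\Ff_W$.

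\smallskip
\emph{Step 2. Principalization in codimension two.}

Fix a resolution $W_1$, and let $P_1,\dots,P_l\subset W_1$ be the subvarieties given by Step 1. For each $j$, choose a point $w$ and a minimal prime $\mathfrak p$ that defines a branch of $P_j$. The ring $(\widehat\Oo_{W_1,w})_{\mathfrak p}$ is regular of dimension two. So its ideal $(t_w,z_w)$ becomes principal after finitely many blow-ups of points at which it is not principal. By Step 1, applied on successive resolutions, each of these points is a branch of an algebraic subvariety of codimension two, and we blow up that subvariety.

We obtain a resolution $\mu\colon W_2\to W_1$ on which $(t_w,z_w)$ is principal over each chosen $\mathfrak p$. Consequently $\Phi_{W_2}$ satisfies \eqref{eq:trunc} for every $E$ whose center on $W_1$ is one of the $P_j$.

It follows that $(t_w,z_w)$ becomes principal on $W_2$ over \emph{every} minimal prime of $(t'_w,z'_w)$, for \emph{every} $w\in W_1$. Indeed, by Step 1, a point where this fails is a branch of a subvariety of $W_2$ that maps onto some $P_j$. The divisor obtained by blowing up this subvariety would violate \eqref{eq:trunc}.

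\smallskip
\emph{Step 3. Conclusion.}

Let $w\in W_1$. The blow-up of $(t_w',z_w')$ has fibers of dimension at most one. So the Rees valuations of this ideal are centered at its minimal primes. By Step 2, all Rees valuations of $(t_w,z_w)$ are therefore given by branches of components of $D$ on $W_2$.

Put $\mathfrak a:=\mu_*\Oo_{W_2}(-a\Phi_{W_2})$. By flat base change, the completion of this coherent ideal at each $w$ is the integral closure of $(t_w,z_w)$. On a resolution $W$ that principalizes $\mathfrak a$, all the ideals $(t_w,z_w)$ are thus principal. This proves \eqref{eq:trunc} with $\Phi=\Phi_W$.

If $w\in\Supp(D-\Phi)$, then $z_w'$ is not a unit, so $t_w'$ is. This gives (1) with $\Xi=\Phi-\Lambda$.

For (2), pass to a higher resolution with a divisor $E$ that maps onto $C$. Dividing $p^*\omega$ by an equation of $\Xi$ gives an $\Oo(M)$-valued rational form near $E$. At each point of $E$ it is formally a unit times $p^*\eta$. By Lemma \ref{lem:residue}, its residue is a non-zero regular section of $\Oo_E(M)$. Since $M|_E$ is pulled back from $C$, we get $M\cdot C\ge0$.
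\end{proof}

\subsection{Adjunction to special centers}

A special center $Z$ of $X$ \emph{survives} on a model $Y$ if $X\bir Y$ is an isomorphism at the generic point of $Z$. We then write $Z_Y$ for its transform.

\begin{prop}\label{prop:adj}
Let $Z$ be a special center of $X$. There are a smooth projective variety $T$ with a generically finite surjection $T\to Z$, a nef Cartier divisor on $T$ with closure $\Mm$, and a DCC set $I\subset[0,1]$ with the following properties.

Let $Y$ be an admissible model on which $Z$ survives, and let $T_Y$ be the normalization of $Z_Y$ in $\Cc(T)$. Then there is an lc generalized pair $(T_Y,\Delta_Y,\Mm)$, whose log discrepancies we denote by $\ell_Y$, such that:
\begin{enumerate}
\item $K_{T_Y}+\Delta_Y+\Mm_{T_Y}\sim_\Qq L_Y|_{T_Y}$, and the coefficients of $\Delta_Y$ lie in $I$.
\item The non-klt locus maps into the union of the special centers of $Y$ of dimension less than $\dim Z$.
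\item If $Y'$ is another such model, then for every prime divisor $P$ over $T$,
\[
\ell_{Y'}(P)-\ell_Y(P)=\ord_P\bigl((q^*L_Y-q'^*L_{Y'})|_T\bigr).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $c$ be the codimension of $Z$, and let $E$ be the divisor obtained by blowing up $Z$. By Lemmas \ref{lem:inv} and \ref{lem:centers}, $\nu_Y(E)=A_Y(E)=c$. Apply Proposition \ref{prop:trunc} to the $(n+1)$-st power of the ideal of $Z_Y$, choosing $W$ to contain $E$. Then $E\subset\Supp(D-\Phi)$.

We have $M=(q^*N_Y-D)+(D-\Phi)$, and $-D$ is nef over $Y$. So $M$ is nef over $Y$ by Proposition \ref{prop:trunc}(2). Write
\[
K_W+B_W+M=q^*L_Y.
\]
This defines a generalized pair on $Y$, relative to the identity of $Y$. Its log discrepancy along a divisor $E'$ is $A_Y(E')-\ord_{E'}\Phi\ge A_{\Ff_Y}(E')\geq 0$. The first inequality is an equality if the center of $E'$ on $W$ meets $E$. So the generalized pair is lc, and $E$ is an lc place. By Proposition \ref{prop:trunc}, $M|_E$ is a nef Cartier divisor, and $M$ is independent of $Y$ near $E$.

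Take a $\Qq$-factorial dlt modification $\widetilde Y\to Y$ that extracts $E$ \cite[Lemma 4.5]{BZ16}. Each extracted divisor $E'$ satisfies $\ord_{E'}\Phi=\nu_Y(E')$. So the pushforward $M_{\widetilde Y}$ is an integral divisor, by \eqref{eq:nu}. Generalized adjunction \cite[Section 4]{BZ16} gives an lc generalized pair on $E\subset\widetilde Y$ with nef part $M|_E$.

Consider its boundary coefficient at a prime divisor $P$. If this is less than one, then the underlying pair on $\widetilde Y$ is plt at the generic point of $P$. Let $m$ be the order of the local class group there. The coefficient equals
\[
\frac{m-1+\sum_j k_jb_j}{m}+e,
\]
where the $b_j$ are the coefficients of $B$ and the $k_j$ are non-negative integers. The number $e$ is the order along $P$ of the restriction to $E$ of the pullback of $M_{\widetilde Y}$ minus $M$. We have $e\ge0$ by the negativity lemma. We also have $me\in\mathbb Z$, since $M$ is integral near $E$. So the coefficients lie in a DCC set independent of $Y$.

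By Lemma \ref{lem:centers}, over a general point of $Z$ the generalized pair on $E$ is crepant birational to $\mathbb P^{c-1}$ with its toric boundary. We can therefore perform adjunction $c-1$ more times, each time on a dlt modification and to an lc place that dominates $Z$. These places are chosen over the generic point of $Z$, independently of $Y$. We arrive at a variety $T$ that is generically finite over $Z$. The nef parts are restrictions of the nef Cartier divisor $M|_E$, so the coefficients stay in a fixed DCC set \cite[Proposition 4.9]{BZ16}. Pushing forward to $T_Y$ gives (1).

On a high resolution, $T$ is a stratum of $B_W^{=1}$ contained in $E$, and the generalized pair on it is obtained by restricting $K_W+B_W+M$. Near $E$ the divisor $M$ is the same for $Y$ and $Y'$, which gives (3). The non-klt locus of the restriction is a union of smaller strata of $B_W^{=1}$. Blowing up one of them gives a divisor $E'$ with $A_{\Ff_Y}(E')=0$. This proves (2).
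\end{proof}

\section{Minimal model program for admissible models}\label{sec:mmp}

\subsection{Contractions and flips}

A ray $R\subset\overline{NE}(Y)$ is \emph{exposed} by a nef $\Rr$-divisor $H$ if $R=H^\perp\cap\overline{NE}(Y)$. We write $\mathbf B_+(H)$ for the augmented base locus. The next proof follows the pattern of the cone theorems in \cite{Spi20,ACSS21}.

\begin{prop}\label{prop:dichotomy}
Let $Y$ be admissible, and let $R$ be an $L_Y$-negative ray exposed by $H$. Then either $N_Y\cdot R=0$, or $H$ is big and $\mathbf B_+(H)$ is tangent.
\end{prop}

\begin{proof}
Suppose that the second alternative fails. Let $V=Y$ if $H$ is not big, and otherwise let $V$ be a non-tangent component of $\mathbf B_+(H)$. Put $d=\dim V$. In both cases $H^d\cdot V=0$ \cite{Bir17}.

\smallskip
\emph{Step 1. There are a finite cover $V'\to V$ with $V'$ normal, a corank one foliation $\Gg$ on $V'$ induced by $\Ff$, and a $\Qq$-divisor $L$ on $Y$ with $L\cdot R<0$, such that}
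\begin{equation}\label{eq:subadj}
(L|_{V'}-K_\Gg)\cdot D_2\cdots D_d\ge0\qquad\text{\emph{for all nef} }D_2,\dots,D_d.
\end{equation}

If $V=Y$, take $\Gg=\Ff_Y$ and $L=L_Y$. Otherwise choose a small ample $\Rr$-divisor $A$ such that $H-A$ is a $\Qq$-divisor with stable base locus $\mathbf B_+(H)$. Let $\Delta_0\sim_\Qq H-A$ be the normalized sum of sufficiently many general members of a sufficiently divisible multiple. Let $c$ be its lc threshold with respect to $(Y,B_Y)$ at the generic point of $V$. Near that point, $V$ is the only non-klt center of $(Y,B_Y+c\Delta_0)$. Put $L=L_Y+c\Delta_0$. Then $L\cdot R<0$.

Take a dlt blow-up $\pi\colon Y'\to Y$ of $(Y,B_Y+c\Delta_0)$ \cite[Section 3]{Fuj21}, and let $\Delta'\ge0$ be the crepant boundary. Every exceptional divisor has coefficient at least one in $\Delta'$. Some normal component $S$ of coefficient one maps onto $V$. It is not invariant, so $\nu_Y(S)=0$. By \eqref{eq:nu} and Lemma \ref{lem:basic}(3),
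\[
\pi^*L=K_{\Ff_{Y'}}+S+\Delta'',\qquad \Delta''\ge0,\quad S\not\subset\Supp\Delta''.
\]
Foliated adjunction \cite[Proposition 3.2]{ACSS21} gives $\pi^*L|_S\sim_\Qq K_{\Ff_S}+\Theta$ with $\Theta\ge0$. Let $g\colon S\to V'$ be the Stein factorization of $S\to V$. Its general fibers are tangent to $\Ff_S$ by (A4), so $\Ff_S=g^{-1}\Gg$ for a corank one foliation $\Gg$.

We check that $(S,\Theta)$ is lc over the generic point of $V'$. By (A3), $q^*N_Y-p^*N_X$ is supported on invariant divisors, so it vanishes over the generic point of $V$. Over that point, the difference between $\Theta$ and the ordinary different of $(Y',\Delta')$ is thus the pushforward of the zero divisor of $p^*\omega$ restricted to the transform $S_W$ of $S$. This effective divisor has class $q^*N_Y|_{S_W}-N_{\Ff_{S_W}}$, which is numerically trivial on a general fiber. So it has no horizontal part, and the two differents agree over the generic point.

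Let $C\subset V'$ be a general complete intersection curve, and put $S_C=g^{-1}(C)$. Near $S_C$ we have
\[
N_{\Ff_S}=g^*N_\Gg-Q_0,\qquad Q_0=\sum_Q(m_Q-1)Q.
\]
Here $Q$ runs over the prime divisors that dominate a $\Gg$-invariant divisor, and $m_Q$ is the multiplicity of $Q$ in the pullback of that divisor. Let $\Sigma\subset C$ be the reduced image of $Q_0|_{S_C}$. Then
\[
K_{S_C}+\Theta|_{S_C}+(g^*\Sigma)_{\rm red}\sim_\Qq g^*\bigl(K_C+\Sigma+(L-K_\Gg)|_C\bigr).
\]
The discriminant of this lc-trivial fibration is at least $\Sigma$, and its moduli part has non-negative degree \cite[Theorem 8.3.7]{Kol07}. Hence $(L-K_\Gg)\cdot C\ge0$, and \eqref{eq:subadj} follows by continuity.

\smallskip
\emph{Step 2. Conclusion.}

Fix an ample divisor $A'$, and let $k<d$ be maximal with $H^k\cdot A'^{\,d-k}\cdot V>0$. The class $\alpha=H^k\cdot A'^{\,d-k-1}$ on $V'$ pushes forward to a non-zero element of $R$. By \eqref{eq:subadj}, $K_\Gg\cdot\alpha\le L\cdot\alpha<0$; in particular $d\geq2$. By bend and break \cite[Corollary 2.28]{Spi20}, a general point of $V'$ lies on a rational curve that is tangent to $\Gg$ and has $H$-degree zero. The images of these curves span $R$, and they are tangent by Lemma \ref{lem:basic}(1).

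Choose an irreducible projective family $\mathcal C\to\mathcal B$ of such curves that covers $V$. Suppose that all its members meet a special center. Apply Lemma \ref{lem:sweep} to a component of $\mathcal C\times_YW$ dominating $\mathcal C$, with its map to $\mathcal B$, and with $P$ the preimage of the special centers. Together with Lemma \ref{lem:basic}, this shows that $V$ is tangent, a contradiction. So a general member meets no special center, and $N_Y\cdot R=0$ by Proposition \ref{prop:bott}.
\end{proof}

\begin{thm}\label{thm:steps}
Let $Y$ be admissible and let $R$ be an $L_Y$-negative extremal ray.
\begin{enumerate}
\item The ray $R$ is exposed, and there is a klt pair $(Y,\Delta)$ with $\Delta\ge B_Y$ and $(K_Y+\Delta)\cdot R<0$. Hence $R$ is spanned by a rational curve and has a projective contraction $\varphi\colon Y\to Y_0$. If $\varphi$ is small, its flip exists.
\item If $\varphi$ is birational, the output $Y^+$ of the divisorial contraction or flip is admissible.
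\end{enumerate}
\end{thm}

\begin{proof}
(1) First assume that $R$ is exposed by $H$. We construct $\Delta$ with $(K_Y+\Delta-\frac12L_Y)\cdot R<0$. If $N_Y\cdot R=0$, take $\Delta=B_Y$.

Otherwise $H$ is big and $\mathbf B_+(H)$ is tangent. Choose a small ample $A$ and an integer $l$ such that $l(H-A)$ is Cartier and its base ideal $\mathfrak b$ has zero set $\mathbf B_+(H)$. Choose $m=kl$ with $N_Y+mA$ ample, and apply Proposition \ref{prop:trunc} to $J=\mathfrak b^k$. Then
\[
M+mq^*H=q^*(N_Y+mA)+\bigl(mq^*(H-A)-D\bigr)+(D-\Phi).
\]
The three terms are respectively nef and big, base point free, and effective. So $M+mq^*H$ is big, and it is non-negative on curves not contained in $\Supp(D-\Phi)$. It is non-negative on the remaining curves by Proposition \ref{prop:trunc}(2). Hence it is nef and big.

Write $K_W+B'=q^*(K_Y+B_Y)$. By \eqref{eq:trunc} and Lemma \ref{lem:basic}(3), $(W,B'+\Phi)$ is sub-lc. So $(W,B'+(1-\delta)\Phi)$ is sub-klt for $0<\delta<1$. It stays sub-klt after we add a suitable effective divisor that is $\Rr$-linearly equivalent to $(1-\delta)(M+mq^*H)$. Pushing forward gives a klt pair $(Y,\Delta)$ with $\Delta\ge B_Y$ and
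\[
K_Y+\Delta\sim_\Rr L_Y-\delta N_Y+(1-\delta)mH.
\]
For small $\delta$ this pair is as required.

By the cone theorem for klt pairs, every exposed $L_Y$-negative ray is now spanned by a curve $C$ with $-L_Y\cdot C\le4n$. So for each ample $\Rr$-divisor $A'$, only finitely many exposed rays are $(L_Y+A')$-negative. By Straszewicz's theorem, every extremal ray is a limit of exposed rays. Therefore every $L_Y$-negative extremal ray is exposed. The contraction and the flip exist by \cite{KM98,BCHM10}.

(2) The variety $Y^+$ is $\Qq$-factorial. Condition (A1) holds because $\Delta\ge B_Y$, and (A2) follows from the negativity lemma.

Suppose that $N_Y\cdot R\neq0$. The exceptional locus of $\varphi$ lies in $\mathbf B_+(H)$, so it is tangent. It therefore does not contain the center of any non-invariant divisor, which gives (A3). All fibers of $\varphi$ are tangent, which gives (A4).

Suppose that $N_Y\cdot R=0$. Then $N_Y$ and $N_{Y^+}$ are pullbacks of the $\Qq$-Cartier divisor $N_{\Ff_{Y_0}}$. So $\nu_{Y^+}=\nu_Y$, which gives (A3). Let $E$ be a divisor whose center on $Y_0$ is a point. The variety $Y_0$ is klt for a suitable boundary, and so is a local index one cover of $N_{\Ff_{Y_0}}$. Let $\widetilde\omega$ generate the conormal sheaf of the cover. On a resolution of the cover, let $\widetilde E$ be a smooth divisor lying above $E$. Pullback of reflexive forms is functorial for morphisms of klt spaces \cite{Keb13}. Since $\widetilde E$ maps to a point, $\widetilde\omega$ pulls back to zero on $\widetilde E$. If $E$ were not invariant, this would contradict $\nu_Y(E)=0$. So (A4) holds.
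\end{proof}

\subsection{Scaling}\label{sec:scaling}

By Theorem \ref{thm:steps}, we can run any $(K_\Ff+B)$-MMP $X=X_0\bir X_1\bir\cdots$, and all the $X_i$ are admissible. We write $L_i=L_{X_i}$ and denote by $R_i$ the ray contracted on $X_i$.

An ample $\Rr$-divisor $G$ on $X$ is \emph{general} if its coordinates in a basis of $N^1(X)_\Qq$ are linearly independent over $\Qq$. Let $G_i$ be its transform on $X_i$, and put
\[
\lambda_i=\inf\{t\ge0\mid L_i+tG_i\text{ is nef}\}.
\]

\begin{lem}\label{lem:scaling}
The MMP with scaling of a general $G$ exists, and the numbers $\lambda_i$ strictly decrease.
\end{lem}

\begin{proof}
Assume inductively that $L_i+tG_i$ is ample for some $t>\lambda_i$, and that $\lambda_i>0$. Then the face cut out by $H=L_i+\lambda_iG_i$ is $L_i$-negative. By Theorem \ref{thm:steps}, its extremal rays have rational generators, which we normalize to have $L_i$-degree $-1$. They then have the same $G_i$-degree, so they coincide because $G$ is general. Thus the face is a single ray $R_i$, and $H$ descends to an ample class on the base of its contraction. If the contraction is birational, it follows that $L_{i+1}+tG_{i+1}$ is ample for $t$ slightly smaller than $\lambda_i$.
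\end{proof}

\subsection{Special termination}

\begin{thm}\label{thm:special}
In the setting of Theorem \ref{thm:reduction}, for $i\gg0$ the step $X_i\bir X_{i+1}$ is a flip whose flipping locus meets no special center of $X_i$.
\end{thm}

\begin{proof}
There are finitely many divisorial contractions. The finite set of special centers that survive on $X_i$ can only decrease with $i$. So it suffices to treat a special center $Z$ that survives on every $X_i$. We use induction on $\dim Z$. If $Z$ is a point, there is nothing to prove. In general, we may assume that for $i\ge i_0$ each step is a flip and is an isomorphism near all special centers of dimension less than $\dim Z$.

Proposition \ref{prop:adj} gives generalized pairs $(T_i,\Delta_i,\Mm)$ with log discrepancies $\ell_i$. Let $q_i$ denote the morphism from a resolution to $X_i$. On high models of $T$, put
\[
\Gamma_i:=(q_i^*L_i-q_{i+1}^*L_{i+1})|_T.
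\]
By the negativity lemma, $\Gamma_i\ge0$, and its support is the whole preimage of the exceptional locus of the $i$-th contraction. So we must show that $\Gamma_i=0$ for $i\gg0$. By Proposition \ref{prop:adj}(3),
\[
\ell_{i+1}(P)=\ell_i(P)+\ord_P\Gamma_i.
\]

\smallskip
\emph{Step 1. There is $k\ge i_0$ such that $\Gamma_j$ is exceptional over $T_i$ whenever $k\le j<i$.}

Let $\mathcal P$ be the set of prime divisors $P$ over $T$ with $\ell_{i_0}(P)<1$ whose center on $X_{i_0}$ is not contained in a special center of dimension less than $\dim Z$. It is finite by Proposition \ref{prop:adj}(2) and \cite[Proposition 2.36]{KM98}.

Suppose that $P\in\mathcal P$ is a divisor on infinitely many $T_i$. For those $i$ we have $1-\ell_i(P)\in I$, so the non-decreasing sequence $\ell_i(P)$ is eventually constant. We can thus choose $k$ so that each $P\in\mathcal P$ either has constant $\ell_i(P)$ for $i\ge k$, or is not a divisor on any $T_i$ with $i\ge k$.

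Now let $k\le j<i$, and suppose that a divisor $P$ on $T_i$ has $\ord_P\Gamma_j>0$. Then $\ell_{i_0}(P)\le\ell_j(P)<\ell_i(P)\le1$. The center of $P$ on $X_j$ lies in the flipping locus, so $P\in\mathcal P$. This contradicts the choice of $k$.

\smallskip
\emph{Step 2. The case of an MMP with scaling.}

Put $\lambda=\lim\lambda_i$. The $j$-th step is $(L_j+\lambda_jG_j)$-trivial, so
\[
(q_{j+1}^*G_{j+1}-q_j^*G_j)|_T=\Gamma_j/\lambda_j.
\]
Let $\mathbf G$ be the closure of the pullback of $G$ from $X$ to $T$; it is NQC. Let $\Theta\ge0$ be the pushforward of $\sum_{j<k}\Gamma_j/\lambda_j$ to $T_k$. For $t\in[\lambda,\lambda_k]$, the generalized pair $(T_k,\Delta_k+t\Theta,\Mm+t\mathbf G)$ has log canonical class $D_t:=(L_k+tG_k)|_{T_k}$. It is lc, since its log discrepancies are
\[
\ell_0(P)+\sum_{j<k}(1-t/\lambda_j)\ord_P\Gamma_j\ge0.
\]

Let $i>k$ and $t\in[\lambda_i,\lambda_{i-1}]$. On a high model of $T$,
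\[
D_t=(L_i+tG_i)|_{T_i}+\sum_{j=k}^{i-1}(1-t/\lambda_j)\Gamma_j.
\]
The first term is nef. The second is effective, and it is exceptional over $T_i$ by Step 1. So $D_t$ is pseudo-effective for all $t\in[\lambda,\lambda_k]$, and
\[
\sigma_P(D_t)=\sum_{j\ge k}\max\{0,\,1-t/\lambda_j\}\ord_P\Gamma_j\qquad\text{for }t\in(\lambda,\lambda_k].
\]
If $\Gamma_j\ne0$, then one of these functions has a corner at $\lambda_j$. By Lemma \ref{lem:affine}, there is $t_0>\lambda$ such that all of them are affine on $(\lambda,t_0)$. By Lemma \ref{lem:scaling}, $\lambda_j\in(\lambda,t_0)$ for $j\gg0$. Hence $\Gamma_j=0$ for $j\gg0$.

\smallskip
\emph{Step 3. The case $n\le4$.}

Now $\dim T\le2$. Let $i\ge k$, and let $T_i'$ be the normalization in $\Cc(T)$ of the image of $Z$ in the base of the $i$-th flip. A curve contracted by $T_{i+1}\to T_i'$ would be a component of $\Gamma_i$, which Step 1 excludes. So $T_{i+1}=T_i'$, and $T_i\to T_{i+1}$ is a birational morphism. These morphisms are isomorphisms for $i\gg0$. Then $\Gamma_i$ is both pulled back from $T_{i+1}$ and exceptional over it, so it is zero.
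\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:reduction}]
Let $i$ be large enough for Theorem \ref{thm:special}, and suppose that $N_{X_i}\cdot R_i\ne0$. By Theorem \ref{thm:steps} and Proposition \ref{prop:dichotomy}, a flipping curve $C$ is tangent. It meets no special center, so $N_{X_i}\cdot C=0$ by Proposition \ref{prop:bott}, a contradiction. Hence $N_{X_i}\cdot R_i=0$, and
\[
(K_{X_i}+B_i)\cdot R_i=L_i\cdot R_i<0.
\]
The pair $(X_i,B_i)$ is klt by (A1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scaling}]
The MMP exists by Lemma \ref{lem:scaling}. Suppose that it is infinite. By Theorem \ref{thm:reduction}, there is $k$ such that every step with $i\ge k$ is a flip with $(K_{X_i}+B_i)\cdot R_i=L_i\cdot R_i$.

We claim that there are a big $\Rr$-divisor $D$ on $X$ and a constant $c$ such that
\[
|D_i\cdot\gamma|\le c\,|L_i\cdot\gamma|\qquad\text{for all }i\ge k\text{ and }\gamma\in R_i,
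\]
where $D_i$ is the transform of $D$. In case (2), take $D=a(K_\Ff+B)+b(K_X+B)$ and $c=|a+b|$. In case (1), put $\lambda=\lim\lambda_i$. Then $K_\Ff+B+\lambda G$ is pseudo-effective, so $\lambda>0$, and we take $D=G$ and $c=1/\lambda$.

Write $D_k\sim_\Rr A+E$ with $A\geq0$ ample and $E\ge0$. Choose $\delta>0$ such that $\delta c<1$ and $(X_k,B_k+\delta(A+E))$ is klt. All the steps with $i\ge k$ are flips for this pair. This contradicts Theorem \ref{thm:input}(2).

So the MMP ends, either with $L_i$ nef or with a contraction of fiber type. Each step preserves both pseudo-effectivity of $L_i$ and its failure, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:scaling}(2) with $B=0$. The output $Y$ is admissible, hence $\Qq$-factorial and klt. For an invariant divisor $E$ we have $a(E,\Ff)=A_\Ff(E)\ge0$. For a non-invariant one, $\nu_X(E)=0$ gives $a(E,\Ff)=a(E,X)\ge0$. So $\Ff$ is canonical, and so is $\Ff_Y$ by (A2).
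\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:four}]
The steps exist by Theorem \ref{thm:steps}. By Theorem \ref{thm:reduction}, an infinite MMP would give an infinite sequence of flips of a klt pair with rational boundary. This contradicts Theorem \ref{thm:input}(3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:volume}]
Let $Y$ be the minimal model given by Theorem \ref{thm:scaling}. Then $p^*(K_\Ff+B)=q^*L_Y+E$, where $L_Y$ is a nef $\Qq$-divisor and $E\ge0$ is $q$-exceptional. This is the required decomposition, and the volume is $L_Y^n\in\Qq$.
\end{proof}

\end{document}
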